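\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{A topological obstruction to Lipschitz changes of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A probability measure on the line is a Lipschitz image of the Gaussian measure
exactly when it satisfies a Gaussian isoperimetric inequality. We show that in
every higher dimension there is a further, topological, obstruction, which
persists for infinite-dimensional Gaussian sources. As a result, there are
perturbations of the Gaussian measure with isoperimetric constant $1-\epsilon$
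that are not Lipschitz images of any Gaussian measure. Moreover, any map from a
Gaussian measure onto $N$ labelled particles of a mean-field Coulomb gas, a
dilute hard-sphere gas or the Ginibre ensemble has Lipschitz constant at least
a power of $N$. The proof applies Gromov's overlap argument to Gaussian random
simplices.
\end{abstract}

\section{Introduction}

Write $\gamma_n$, or just $\gamma$, for the standard Gaussian measure on $\R^n$.
By Caffarelli's theorem~\cite{Caffarelli}, a probability measure
$e^{-V}d\gamma$ with $V$ convex is the push-forward of $\gamma$ under a
contraction. Results of this type are useful because a Lipschitz map carries
Gaussian inequalities over to its image. In particular, if $\mu=T_\#\gamma$ and
$T$ is $L$-Lipschitz, then
\begin{equation}\label{eq:iso}
  \mu^+(A)\ge L^{-1} I(\mu(A))\qquad\text{for all Borel sets } A.
\end{equation}
Here $\mu^+$ is the lower outer Minkowski content and
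$I=\Phi'\circ\Phi^{-1}$, with $\Phi$ the Gaussian distribution function.
Inequality~\eqref{eq:iso} implies the log-Sobolev and Poincar\'e inequalities
and Gaussian concentration. On the line it also implies the existence of the
map, as one sees by applying it to half-lines (see~\cite{BH,Bobkov}).

\begin{theorem}\label{thm:line}
A probability measure on $\R$ is an $L$-Lipschitz image of $\gamma_1$ if and
only if it satisfies~\eqref{eq:iso}.
\end{theorem}

In higher dimensions, the known constructions ask for some regularity of the
density. Neeman~\cite{Neeman} obtained the following result from the heat flow;
see~\cite{FMS,BP,Gwozdz} for later extensions.

\begin{theorem}\label{thm:neeman}
If $e^{-V}d\gamma_n$ is a probability measure, $D^2V\ge-\lambda$ with
$\lambda\ge1$, and $V$ has oscillation at most $c$, then $e^{-V}d\gamma_n$ is a
$2(2\lambda)^{e^c}$-Lipschitz image of $\gamma_n$.
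\end{theorem}

The non-existence results in~\cite{Neeman} all come from the failure
of~\eqref{eq:iso}, and that paper ends at a case which~\eqref{eq:iso} cannot
decide. The underlying question is whether isoperimetry is the only obstruction
to a Lipschitz change of variables. If the dimension of the source is fixed,
there are also spectral obstructions~\cite{Milman}, but these depend on that
dimension, and for transferring inequalities any source will do, including
Wiener space~\cite{MS}. We therefore use the most generous definition.

\begin{definition}
Let $\G_L$ be the set of probability measures on $\R^n$ that are limits in
distribution of measures $T_\#\gamma_m$, where $m$ is arbitrary and
$T:\R^m\to\R^n$ is $L$-Lipschitz. Put $\LL(\mu)=\inf\{L:\mu\in\G_L\}$.
\end{definition}

The class $\G_L$ contains every image of the Wiener measure under a map that is
$L$-Lipschitz along the Cameron--Martin space: take conditional expectations
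with respect to finitely many coordinates. Our first result is that
Theorem~\ref{thm:line} fails completely in every dimension larger than one.

\begin{theorem}\label{thm:fixed}
For every $n\ge2$ and $\epsilon>0$ there is a probability measure
$d\mu=e^{-V}d\gamma_n$, with $V\ge-\epsilon$ and
$\int e^{|V|/\epsilon}d\gamma\le2$, such that
\begin{equation}\label{eq:iso-eps}
  \mu^+(A)\ge(1-\epsilon)I(\mu(A))\qquad\text{for all Borel sets } A,
\end{equation}
and yet $\LL(\mu)=\infty$.
\end{theorem}

By Theorem~\ref{thm:line}, every real-valued $1$-Lipschitz function maps this
$\mu$ to a $(1-\epsilon)^{-1}$-Lipschitz image of $\gamma_1$. Our main result
shows that the same obstruction is present in standard models of statistical
mechanics. All that it requires is that particles avoid one another.

\begin{theorem}\label{thm:particles}
Let $d,N\ge2$, and let $\mu$ be a permutation-invariant law of $N$ points
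$x_1,\dots,x_N\in\R^d$. Suppose that $x_1$ and $(x_1,x_2)$ have Lebesgue
densities bounded by $M$, and that
\begin{equation}\label{eq:repulsion}
  \mu(|x_1-x_2|\le s)=o(s^d)\qquad\text{as } s\to0 .
\end{equation}
Then $\LL(\mu)\ge c\,N^{1/(8d^2+6d)}$, where $c>0$ depends only on $d$ and $M$.
\end{theorem}

No uniformity in $N$ is assumed in~\eqref{eq:repulsion}. We check in
Section~\ref{sec:particles} that the hypotheses hold, with $M$ independent of
$N$, for each of the following measures (here $\beta>0$ is fixed):
\begin{enumerate}
\item[(a)] the planar Coulomb gas,
  $d\mu\propto\prod_{i<j}|x_i-x_j|^{\beta/N}d\gamma_{2N}$;
\item[(b)] the Coulomb gas in dimension $d\ge3$,
  $d\mu\propto\exp\bigl(-\frac\beta N\sum_{i<j}|x_i-x_j|^{2-d}\bigr)d\gamma_{dN}$;
\item[(c)] hard spheres, that is, $\gamma_{dN}$ conditioned on
  $\min_{i<j}|x_i-x_j|\ge R$, for any $0<R\le N^{-1/d}$;
\item[(d)] the Ginibre ensemble, with density proportional to
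  $\prod_{i<j}|x_i-x_j|^2e^{-N\sum_i|x_i|^2}$ on $(\R^2)^N$;
\item[(e)] certain perturbations of $\gamma_{dN}$ that
  satisfy~\eqref{eq:iso-eps}.
\end{enumerate}
Rosenzweig~\cite{Rosenzweig} proved a log-Sobolev inequality for~(a) that is
uniform in $N$, and Becker and Menegaki~\cite{BM} proved uniform Poincar\'e
inequalities for weakly coupled Coulomb gases in dimension $d\ge3$. For ordered
log-gases on the line, such inequalities follow from Caffarelli's
theorem~\cite{CL}. Theorem~\ref{thm:particles} shows that for labelled
particles in dimension $d\ge2$, no Lipschitz map from a Gaussian measure can
produce them.

Both results come from an inequality for differential forms that holds
throughout $\G_L$ (Theorem~\ref{thm:forms}). Its simplest consequence is the
following lower bound on densities.

\begin{theorem}\label{thm:ball}
Let $n\ge2$ and $L,M\ge1$. If $\mu\in\G_L$ has a Lebesgue density $\rho\le M$ on
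$\R^n$, then $\rho\ge cL^{-n}$ almost everywhere on some ball of radius
$c/(ML^{n-1})$, where $c>0$ depends only on $n$.
\end{theorem}

The topological step, Lemma~\ref{lem:overlap}, is an adaptation of Gromov's
proof of the overlap theorem~\cite{Gromov10}, in the form given by Dotterrer,
Kaufman and Wagner~\cite{DKW}. The random simplices generalize the rotation
argument of Maurey and Pisier~\cite{Pisier}. The closest relative of
Theorem~\ref{thm:ball} is Gromov's waist inequality~\cite{Gromov03}, which
produces one large fibre of a map, and which Klartag~\cite{Klartag} transferred
to other measures by Lipschitz maps. Obstructions of a different nature, for
Riemannian targets and a source of the same dimension, were found by Dudarov
and Mikulincer~\cite{DM}.

\section{Random simplices}\label{sec:simplices}

For a differential form $\omega=\sum_J\omega_J\,\ud x_J$ on a Euclidean space,
let $|\omega|=(\sum_J\omega_J^2)^{1/2}$. Pulling back a $k$-form by an
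$L$-Lipschitz map multiplies this norm by at most $L^k$. In this section and
the next, $d\ge2$ is fixed, and $C$ denotes constants that depend only on $d$.

Let $S_k=\{s\in\R^{k+1}:|s|=1,\ s_i\ge0\text{ for all }i\}$. A tuple
$\mathbf x=(x_0,\dots,x_k)$ of points of $\R^m$ defines a singular simplex
\[
  \sigma_{\mathbf x}:S_k\to\R^m,\qquad \sigma_{\mathbf x}(s)=\sum_{i=0}^k s_ix_i,
\]
whose faces are the simplices defined by the subtuples of $\mathbf x$. We
always take the $x_i$ to be independent with law $\gamma_m$, and we usually
write $\sigma$ for $\sigma_{\mathbf x}$. The next lemma is the reason that $m$
plays no role.

\begin{lemma}\label{lem:simplex}
Let $T:\R^m\to\R^n$ be smooth and $L$-Lipschitz, and let $\mu=T_\#\gamma_m$. For
$k\le d$ and every Borel $k$-form $\omega$ on $\R^n$,
\[
  \E\int_{S_k}|(T\circ\sigma)^*\omega|\le CL^k\int|\omega|\,d\mu .
\]
\end{lemma}

\begin{proof}
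Fix $s\in S_k$ and an orthonormal basis $e_1,\dots,e_k$ of the tangent space at
$s$. Since $s,e_1,\dots,e_k$ are orthonormal, $X=\sigma(s)$ and
$G_j=\partial_{e_j}\sigma(s)$ are independent standard Gaussian vectors. The
$k\times k$ minors of $(G_1,\dots,G_k)$ are orthogonal in $L^2$ and have second
moment $k!$. Therefore
\[
  \E\bigl[(T^*\omega)_X(G_1,\dots,G_k)^2\bigm|X\bigr]
  =k!\,|T^*\omega|^2(X)\le k!\,L^{2k}|\omega|^2(T(X)).
\]
Take square roots, and then integrate over $X$ and $s$.
\end{proof}

A \emph{$k$-cochain} is a measurable function $a:(\R^m)^{k+1}\to\Z/2\Z$, taken
up to null sets. Its norm and coboundary are
\[
  \|a\|=\Pr(a(\mathbf x)=1),\qquad
  \delta a(x_0,\dots,x_{k+1})=\sum_{i=0}^{k+1}a(x_0,\dots,\widehat{x_i},\dots,x_{k+1}).
\]
A $0$-cochain with $\delta a=0$ is constant. If $k\ge1$ and $\delta a=0$, then
there is a $(k-1)$-cochain $b$ with
\begin{equation}\label{eq:fill}
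  \delta b=a\quad\text{and}\quad\|b\|\le\|a\| .
\end{equation}
Indeed, $b=a(w,\cdot)$ solves $\delta b=a$ for almost every $w\in\R^m$, and the
Gaussian average over $w$ of its norm is $\|a\|$.

Now fix a cubical grid in $\R^d$. A \emph{cell} is a closed face, of any
dimension, of one of its cubes. We write $\partial\tau$ for the set of facets
of a cell $\tau$; this set is empty if $\tau$ is a vertex.

\begin{lemma}\label{lem:overlap}
Suppose that to each cell $\tau$ is assigned a $(d-\dim\tau)$-cochain $a_\tau$,
in such a way that
\begin{equation}\label{eq:chain}
  \delta a_\tau=\sum_{\tau'\in\partial\tau}a_{\tau'},\qquad
  \sum_\tau\|a_\tau\|<\infty,\qquad
  \sum_{\dim Q=d}a_Q=1 .
\end{equation}
Then $\|a_\tau\|\ge c_0$ for some cell $\tau$, where $c_0>0$ depends only on $d$.
\end{lemma}

\begin{proof}
By induction on $\dim\tau$ we construct cochains
\[
  z_\tau=a_\tau+\sum_{\tau'\in\partial\tau}b_{\tau'}
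\]
and, when $\dim\tau<d$, cochains $b_\tau$ with $\delta b_\tau=z_\tau$ and
$\|b_\tau\|\le\|z_\tau\|$. If this has been done in lower dimensions, then
\[
  \delta z_\tau=\sum_{\tau'\in\partial\tau}
  \Bigl(a_{\tau'}+a_{\tau'}+\sum_{\tau''\in\partial\tau'}b_{\tau''}\Bigr)=0,
\]
because each $\tau''$ occurs twice. So~\eqref{eq:fill} provides $b_\tau$. The
same induction gives $\|z_\tau\|\le C\sum_{\tau'\subseteq\tau}\|a_{\tau'}\|$,
and in particular $\sum_\tau\|b_\tau\|<\infty$.

Suppose that $\|a_\tau\|<c_0$ for all $\tau$. If $c_0$ is small, then for each
cube $Q$ the constant $z_Q$ has norm less than one, and so it is zero. Thus
$a_Q=\sum_{\tau\in\partial Q}b_\tau$. Sum this identity over all cubes. Almost
surely only finitely many terms are non-zero, and each $(d-1)$-dimensional cell
belongs to two cubes. We obtain $1=0$, a contradiction.
\end{proof}

\section{An inequality for forms from topological overlap}

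For a probability measure $\mu$ and a $d$-form $\omega$ on $\R^n$, define the
flat norm
\[
  \|\omega\|_\mu=\inf_\alpha\int\bigl(|\alpha|+|\omega-\ud\alpha|\bigr)\,d\mu ,
\]
where $\alpha$ ranges over smooth $(d-1)$-forms such that $\alpha$ and
$\ud\alpha$ are bounded. Informally, $\|\omega\|_\mu$ is small if $\omega$ can
be moved at little cost to a region that $\mu$ hardly charges. Let
$\pi:\R^n\to\R^d$ be the projection onto the first $d$ coordinates, and for a
function $f$ on $\R^d$ put
\[
  \omega_f=(f\circ\pi)\,\ud x_1\wedge\dots\wedge\ud x_d .
\]

\begin{theorem}\label{thm:forms}
Let $n\ge d\ge2$ and $L,M\ge1$. Suppose that $\mu\in\G_L$ and that $\pi_\#\mu$
has a density $\rho\le M$. Then there is a ball $B\subset\R^d$ of radius
$c/(ML^{d-1})$ such that
\begin{equation}\label{eq:forms}
  \|\omega_f\|_\mu\ge cL^{-d}\int_{\R^d}f(y)\,dy
\end{equation}
for every smooth $f\ge0$ supported in $B$. Here $c>0$ depends only on $d$.
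\end{theorem}

The choice $\alpha=0$ shows that $\|\omega_f\|_\mu\le\int f\rho$. Hence
\begin{equation}\label{eq:density}
  \rho\ge cL^{-d}\quad\text{almost everywhere on } B,
\end{equation}
and the case $d=n$ is Theorem~\ref{thm:ball}.

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Until the last step, assume that $\mu=T_\#\gamma_m$ with $T$ smooth and
$L$-Lipschitz. Put $F=\pi\circ T$ and $r=c_1/(ML^{d-1})$, where $c_1\le1$ is a
small constant depending on $d$.

\emph{Step 1: counting intersections.}
Let $J\subseteq\{1,\dots,d\}$ have $k$ elements, and let $W\subseteq\R^J$ and
$U\subseteq\R^{J^c}$ be Borel sets. By the area formula and
Lemma~\ref{lem:simplex}, applied to $(1_{W\times U}\circ\pi)\,\ud x_J$,
\begin{equation}\label{eq:area}
  \int_W\E\,\#\{s\in S_k:F(\sigma(s))\in\{w\}\times U\}\,dw
  \le CL^k\,\pi_\#\mu(W\times U).
\end{equation}
Since $\rho\le M$, it follows that for each $U$ and almost every $w$,
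\begin{equation}\label{eq:count}
  \E\,\#\{s\in S_k:F(\sigma(s))\in\{w\}\times U\}\le CML^k|U| .
\end{equation}

For a $d$-simplex $\sigma$, let $D_y\in\Z$ be the degree of
$F\circ\sigma:S_d\to\R^d$ at $y$. Along almost every line parallel to a
coordinate axis, $D_y$ changes only at points of $F(\sigma(\partial S_d))$, and
there by at most the number of preimages in $\partial S_d$. Join $y$ to $y+z$
by $d$ segments parallel to the axes, and apply~\eqref{eq:count} with $k=d-1$
to each segment and each facet of $S_d$. This gives
\begin{equation}\label{eq:degree}
  \E|D_{y+z}-D_y|\le CML^{d-1}|z|\qquad\text{for almost every } (y,z).
\end{equation}

\emph{Step 2: a point of odd degree.}
Consider the grid with vertex set $u+r\Z^d$. For a cell $\tau$ of dimension
$d-k$, let
\[
  N_\tau(\mathbf x)=\#\{s\in S_k:F(\sigma_{\mathbf x}(s))\in\tau\}.
\]
Almost every $u\in[0,r)^d$ has the following four properties.
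\begin{enumerate}
\item[(i)] For almost every tuple $\mathbf x$ of length at most $d+2$, the map
  $F\circ\sigma_{\mathbf x}$ and its restrictions to all faces are transverse
  to the affine hull of every cell. This follows from the theorems of Sard and
  Fubini.
\item[(ii)] $\E N_\tau\le CML^kr^{d-k}$ for every cell of dimension $d-k\ge1$.
  This is~\eqref{eq:count}.
\item[(iii)] $\sum_\tau\E N_\tau<\infty$. Indeed, this sum is integrable in $u$,
  by~\eqref{eq:area} with $W\times U=\R^d$.
\item[(iv)] For every vertex $y$, inequality~\eqref{eq:degree} holds for almost
  every $z$.
\end{enumerate}
Fix such a $u$, and let $a_\tau$ be $N_\tau$ modulo $2$. If $\dim\tau=d-k$, then
by~(i) the preimage of $\tau$ in a random $(k+1)$-simplex is almost surely a
compact one-dimensional manifold. Its endpoints are the points of
$\partial S_{k+1}$ that are mapped into $\tau$, together with the points that
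are mapped into a facet of $\tau$. Again by~(i), no endpoint is counted twice
in this description. The number of endpoints is even, and this is the first
identity in~\eqref{eq:chain}. The second condition in~\eqref{eq:chain} follows
from~(iii), and the third says that $F(x_0)$ lies in exactly one cube.

By~(ii), every cell of positive dimension has $\|a_\tau\|\le CML^{d-1}r=Cc_1$,
which is less than $c_0$ if $c_1$ is small. The cell supplied by
Lemma~\ref{lem:overlap} is therefore a vertex $y$. Since $D_y\equiv N_y$ modulo
$2$, we conclude that $\E|D_y|\ge c_0$.

\emph{Step 3: Stokes' theorem.}
Let $f\ge0$ be smooth and supported in $B(y,r)$. By~(iv), and decreasing $c_1$
if necessary,
\[
  \E\Bigl|\int f(y')D_{y'}\,dy'\Bigr|
  \ge\bigl(\E|D_y|-CML^{d-1}r\bigr)\int f\ge\frac{c_0}2\int f .
\]
On the other hand, for every admissible $\alpha$,
\begin{align*}
  \int f(y')D_{y'}\,dy'&=\int_{S_d}(T\circ\sigma)^*\omega_f\\
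  &=\int_{\partial S_d}(T\circ\sigma)^*\alpha
   +\int_{S_d}(T\circ\sigma)^*(\omega_f-\ud\alpha).
\end{align*}
By Lemma~\ref{lem:simplex}, the expected absolute value of the last line is at
most $CL^d\int(|\alpha|+|\omega_f-\ud\alpha|)\,d\mu$. This
proves~\eqref{eq:forms}.

\emph{Step 4: approximation.}
For a general $\mu\in\G_L$, choose $L$-Lipschitz maps $T_j$ whose laws converge
to $\mu$; by mollification we may take them smooth. For $0<\eta\le1$, the map
$(x,z)\mapsto T_j(x)+\eta z$ is smooth and $2L$-Lipschitz. As $j\to\infty$, the
density of the projection of its law converges uniformly to a Gaussian
convolution of $\rho$, which is at most $M$. Letting $\eta\to0$ slowly, we obtain
measures $\mu_j\to\mu$ to which Steps 1--3 apply with parameters $2L$ and $2M$.

Let $B(y_j,r')$ be the resulting balls. By~\eqref{eq:density}, their
$\pi_\#\mu_j$-measures are bounded below, so tightness shows that $(y_j)$ is
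bounded. Pass to a subsequence with $y_j\to y$. If $f$ is supported in
$B(y,r'/2)$ and $\alpha$ is admissible, then $|\alpha|+|\omega_f-\ud\alpha|$ is
bounded and continuous, so the lower bound for its $\mu_j$-integral passes to
the limit.
\end{proof}

\section{Isoperimetry for densities with zeros}\label{sec:zeros}

Theorem~\ref{thm:ball} excludes any bounded density that tends to zero at a
dense set of points. We now show that zeros of low order in codimension at
least two are almost invisible to the isoperimetric inequality. In this section
$\E$ is integration against $\gamma_n$. For $t\in[0,1]$, define
\[
  \chi_t(s)=\Bigl(\frac{s^2+t^2}{s^2+1}\Bigr)^{1/2}.
\]
Then $\chi_t\le1$, $|(\log\chi_t)'(s)|\le1/s$ and $1/\chi_t(s)\le1+1/s$.

\begin{lemma}\label{lem:zeros}
For every $\epsilon>0$ there is $a_0>0$ with the following property. Let
$d\ge2$, and let $w_k(x)=P_kx-q_k$ be finitely or countably many affine maps
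$\R^n\to\R^d$ with $P_kP_k^T=\mathrm{Id}$. Let $a_k>0$ satisfy
$a:=\sum_ka_k\le a_0$, let $t\in[0,1]$, and put
\[
  h=\prod_k\chi_t(|w_k|)^{a_k},\qquad d\mu=\frac{h}{\E h}\,d\gamma_n .
\]
Then $\E h^{-1/a}\le3$, $\E h\ge3^{-a}$, and $\mu$ satisfies~\eqref{eq:iso-eps}.
\end{lemma}

\begin{proof}
The density of $w_k$ is at most $(2\pi)^{-d/2}$, which gives
$\E|w_k|^{-1}\le2$. By the arithmetic--geometric mean inequality,
$\E h^{-1/a}\le\sum_k\frac{a_k}a\E(1+|w_k|^{-1})\le3$, and then Jensen's
inequality gives $\E h\ge3^{-a}$. The partial products defining $h$ are bounded,
and smooth away from finitely many affine subspaces of codimension $d\ge2$. By
dominated convergence, $h\in W^{1,1}(\gamma)$ and
\begin{equation}\label{eq:gradh}
  |\nabla h|\le h\sum_k\frac{a_k}{|w_k|}.
\end{equation}

We first prove a Hardy inequality. Let $g\ge0$ be a bounded function in
$W^{1,1}(\gamma)$ with $\gamma(g>0)\le2/3$, and write $p_v=\gamma(g>v)$. The
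coarea formula and the Gaussian isoperimetric inequality give
\begin{equation}\label{eq:coarea}
  \int_0^\infty I(p_v)\,dv\le\E|\nabla g| .
\end{equation}
For a standard Gaussian variable $Z$ we have
$\E[|Z|1_{\{g>v\}}]\le2I(p_v/2)\le2I(p_v)$. Integrating in $v$ and summing over
the coordinates of $P_kx$ yields $\E[g|P_kx|]\le2d\,\E|\nabla g|$. The vector
field $P_k^Tw_k/(|w_k|^2+\eta^2)^{1/2}$ has norm at most one and divergence at
least $(d-1)/(|w_k|^2+\eta^2)^{1/2}$. Integrating by parts against $g\,d\gamma$
and letting $\eta\to0$, we get
\begin{equation}\label{eq:hardy}
  \E\frac g{|w_k|}\le\frac{\E[g|P_kx|]+\E|\nabla g|}{d-1}\le5\,\E|\nabla g| .
\end{equation}

Now let $f$ be a $[0,1]$-valued Lipschitz function with $0<\gamma(f>0)\le2/3$,
and take $g=fh$. By~\eqref{eq:gradh} and~\eqref{eq:hardy},
$\E|\nabla g|\le\E[h|\nabla f|]+5a\,\E|\nabla g|$. The function $K(p)=I(p)/p$ is
decreasing, so~\eqref{eq:coarea} gives $\E|\nabla g|\ge K(\gamma(f>0))\,\E g$.
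Hence
\begin{equation}\label{eq:functional}
  \int|\nabla f|\,d\mu\ge(1-5a)\,K(\gamma(f>0))\int f\,d\mu .
\end{equation}

It suffices to prove~\eqref{eq:iso-eps} for closed $A$ with $0<\mu(A)<1$, since
$\mu^+(A)=\infty$ if $\mu(\bar A)>\mu(A)$. Let $A'$ be one of $A$ and $A^c$, chosen
so that $p:=\mu(A')\le1/2$. By H\"older's inequality,
\[
  \gamma(A')\le\bigl(\E[h1_{A'}]\bigr)^{1/(1+a)}\bigl(\E h^{-1/a}\bigr)^{a/(1+a)}
  \le3^ap^{1/(1+a)},
\]
which is less than $2/3$ for small $a$. Let
$f_\eta=(1-\operatorname{dist}(\cdot,A)/\eta)_+$. Apply~\eqref{eq:functional}
to $f_\eta$ if $A'=A$, and to $1-f_\eta$ otherwise. As $\eta\to0$, we obtain
\[
  \mu^+(A)\ge(1-5a)\,p\,K(\gamma(A'))
  \ge(1-5a)\,\frac{K(3^ap^{1/(1+a)})}{K(p)}\,I(p).
\]
Since $K$ is continuous and positive on $(0,1)$, and $K(p)\sim\sqrt{2\log(1/p)}$
as $p\to0$, the ratio tends to one as $a\to0$, uniformly in $p\in(0,1/2]$.
Finally, $I(p)=I(\mu(A))$.
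\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Apply Lemma~\ref{lem:zeros} with $d=n$, $P_k=\mathrm{Id}$, $t=0$, $a_k=2^{-k}a$,
and $(q_k)_{k\ge1}$ dense in $\R^n$. Here $V=\log\E h-\log h$, so
$V\ge-a\log3$ and, for $a\le\epsilon$,
\[
  \E e^{|V|/\epsilon}\le3^{a/\epsilon}\,\E h^{-1/\epsilon}\le3^{2a/\epsilon}.
\]
For small $a$, this gives the bounds on $V$, and~\eqref{eq:iso-eps} holds. The
Lebesgue density of $\mu$ is bounded. Since $h(x)\le|x-q_k|^{a_k}$ for every
$k$, its essential infimum on every ball is zero. By Theorem~\ref{thm:ball},
$\mu$ belongs to no $\G_L$.
\end{proof}

\section{Lower bounds from collisions}\label{sec:particles}

For a particle system, the density of $x_1$ may be positive everywhere, so
\eqref{eq:density} gives no contradiction and we need all of
Theorem~\ref{thm:forms}. The idea is to approximate a form in $x_1$ by an
average, over $j$, of forms in the differences $x_1-x_j$. The errors involving
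different particles are orthogonal, and so their average is small. Each form in
$x_1-x_j$ can then be moved onto the collision set, where it costs nothing.

\begin{proof}[Proof of Theorem~\ref{thm:particles}]
Here $c$ and $C$ depend only on $d$ and $M$, and $\E$ is integration against
$\mu$. We write $\avg_j$ for the average over $j=2,\dots,N$, and $\ud x_1$ for
the volume form of the first particle. Suppose that $\mu\in\G_L$. The Gaussian
Poincar\'e inequality, passed to the limit, gives
\begin{equation}\label{eq:variance}
  \operatorname{Var}_\mu(g)\le L^2\operatorname{Lip}(g)^2
\end{equation}
for all bounded Lipschitz $g$. Since $x_1$ has a density $\rho\le M$, this forces
$L\ge c$. It is therefore enough to treat $L\ge1$, and we may also assume
$M\ge1$.

Let $B(y,r)$, with $r=cL^{1-d}\le1$, be the ball that Theorem~\ref{thm:forms}
provides for the projection onto $x_1$. Fix a smooth radial probability density
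$\kappa$ supported in the open unit ball of $\R^d$, and put
$\kappa_s=s^{-d}\kappa(\cdot/s)$. For a parameter $0<\eta\le r/2$, define
\[
  \psi=\kappa_{r/2}(\cdot-y),\qquad \rho_\eta=\rho*\kappa_\eta,\qquad
  \omega=\psi(x_1)\rho_\eta(x_1)\,\ud x_1 .
\]
By~\eqref{eq:density}, $\rho_\eta\ge cL^{-d}$ on the support of $\psi$, and
so~\eqref{eq:forms} gives
\begin{equation}\label{eq:lower}
  \|\omega\|_\mu\ge cL^{-2d}.
\end{equation}

We now bound $\|\omega\|_\mu$ from above. Let $\vartheta$ be the solid-angle form
on $\R^d\setminus\{0\}$, normalized to have integral one over spheres centred at
the origin. For $0<s<\eta$, define
\[
  \theta_s(w)=\Bigl(\int_{B(0,|w|)}(\kappa_\eta-\kappa_s)\Bigr)\vartheta(w).
\]
This $(d-1)$-form extends smoothly across the origin, and it satisfies
\[
  \ud\theta_s=(\kappa_\eta-\kappa_s)\,\ud w,\qquad
  |\theta_s(w)|\le C|w|^{1-d}1_{\{|w|\le\eta\}},
\]
where $\ud w$ is the volume form of $\R^d$. Put $w_j=x_1-x_j$, viewed as a
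linear map $\R^{dN}\to\R^d$, and set
\[
  \alpha=\psi(x_1)\avg_j w_j^*\theta_s .
\]
Expanding the wedge product gives $w_j^*(\ud w)=\ud x_1+\xi_j$. Here $\xi_j$ is a
sum of $2^d-1$ signed monomials, each of which involves only the particles $1$
and $j$ and contains at least one differential of $x_j$. The forms $\xi_j$ are
therefore mutually orthogonal. With $S(z)=\avg_j\kappa_\eta(z-x_j)$, we have
\begin{align*}
  \omega-\ud\alpha
  ={}&\psi(x_1)\bigl(\rho_\eta(x_1)-S(x_1)\bigr)\ud x_1
   -\psi(x_1)\avg_j\kappa_\eta(w_j)\,\xi_j\\
  &+\psi(x_1)\avg_j\kappa_s(w_j)\,w_j^*(\ud w)
   -\ud(\psi(x_1))\wedge\avg_j w_j^*\theta_s .
\end{align*}
Call these four terms $R_1,\dots,R_4$.

The density of $(x_1,w_j)$ is at most $M$, and $\int_{\R^d}|\theta_s|\le C\eta$.
Hence
\[
  \E|\alpha|+\E|R_4|\le C\eta\int_{\R^d}(\psi+|\nabla\psi|)\le C\eta/r .
\]
By~\eqref{eq:repulsion},
\[
  \E|R_3|\le Cr^{-d}s^{-d}\mu(|x_1-x_2|\le s)\to0\qquad\text{as } s\to0 .
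\]
The orthogonality of the $\xi_j$ and the bound $\E\psi(x_1)\le M$ give
\[
  \E|R_2|\le C\eta^{-d}N^{-1/2}.
\]
To bound $R_1$, let $Y_\zeta=\avg_je^{-i\zeta\cdot x_j}$ for $\zeta\in\R^d$. Its
real and imaginary parts are $|\zeta|(N-1)^{-1/2}$-Lipschitz, so
$\E|Y_\zeta-\E Y_\zeta|\le CL|\zeta|N^{-1/2}$ by~\eqref{eq:variance}. Since
$\E S(z)=\rho_\eta(z)$ for each fixed $z$, Fourier inversion shows that
\[
  \E\sup_z|S(z)-\rho_\eta(z)|
  \le C\int|\hat\kappa(\eta\zeta)|\,\E|Y_\zeta-\E Y_\zeta|\,d\zeta
  \le CL\eta^{-d-1}N^{-1/2}.
\]
As $\psi\le Cr^{-d}$, it follows that $\E|R_1|\le CLr^{-d}\eta^{-d-1}N^{-1/2}$.

Letting $s\to0$ and comparing with~\eqref{eq:lower}, we arrive at
\[
  cL^{-2d}\le C\eta/r+CLr^{-d}\eta^{-d-1}N^{-1/2}.
\]
Take $\eta$ to be a small enough multiple of $rL^{-2d}$ that the first term on
the right is at most half of the left side. Then $\eta\ge cL^{1-3d}$, and so
\[
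  N^{1/2}\le CL^{2d+1+d(d-1)+(d+1)(3d-1)}=CL^{4d^2+3d}. \qedhere
\]
\end{proof}

It remains to check the examples from the introduction. In (a), (b) and (c), the
conditional law of $x_1$ given the other particles is
$H\,d\gamma_d/\int H\,d\gamma_d$ for an explicit function $H$. If the Lebesgue
density of this law is always at most $M_0\ge1$, then by symmetry $x_1$ and
$(x_1,x_2)$ have densities at most $M_0^2$.

In (a) we may take
\[
  H(z)=\prod_{j\ge2}\Bigl(\frac{|z-x_j|}{\max(1,|x_j|)}\Bigr)^{\beta/N}
  \le(1+|z|)^\beta .
\]
The mean of $\log|z-x_j|$ over the circle $|z|=u$ is $\log\max(u,|x_j|)$, which
is at least $\log\min(1,u)+\log\max(1,|x_j|)$. By Jensen's inequality,
$\int H\,d\gamma_2\ge e^{-C\beta}$. In (b) we take
$H(z)=\exp(-\frac\beta N\sum_{j\ge2}|z-x_j|^{2-d})\le1$, and the same lower bound
holds because $\sup_q\int|z-q|^{2-d}d\gamma_d(z)<\infty$. In (c), $H$ is the
indicator of the complement of $N-1$ balls of radius $R$. Each ball has Gaussian
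measure at most $R^d/2$, so $\int H\,d\gamma_d\ge1/2$. In all three cases $M_0$
is independent of $N$. Moreover $H(z)\to0$ as $z\to x_2$, and the resulting
bound on the conditional density near $x_2$ is uniform in $x_2,\dots,x_N$. This
gives~\eqref{eq:repulsion}.

The ensemble (d) is determinantal, with a Hermitian kernel whose diagonal is at
most $N/\pi$. Its one- and two-point functions are thus at most $N/\pi$ and
$(N/\pi)^2$, and we may take $M=1$. The density of $(x_1,x_2)$ is a Gaussian
times a polynomial that vanishes when $x_1=x_2$, which
implies~\eqref{eq:repulsion}. For (e), use Lemma~\ref{lem:zeros} with $t=0$,
the maps $(x_i-x_j)/\sqrt2$ for $i<j$, and equal exponents. The density of $\mu$
with respect to $\gamma_{dN}$ is at most $3^a$, and it tends to zero uniformly as
$|x_1-x_2|\to0$.

\section{On the scope of the results}

Theorem~\ref{thm:ball} needs some hypothesis such as the upper bound on the
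density, since a Lipschitz image of $\gamma$ may be singular. The order $L^{-n}$
of its conclusion is attained by the dilation $x\mapsto Lx$. In
Theorem~\ref{thm:particles}, the measure $\gamma_{dN}$ shows
that~\eqref{eq:repulsion} cannot be dropped.

The gap between isoperimetry and transport does not depend on $V$ being
singular. In the proof of Theorem~\ref{thm:fixed}, keep only finitely many of
the points $q_k$ and take $t>0$. Then $V$ is smooth and bounded, with bounded
Hessian, so Theorem~\ref{thm:neeman} applies, while~\eqref{eq:iso-eps} still
holds by Lemma~\ref{lem:zeros}. These measures approximate the one in
Theorem~\ref{thm:fixed}, and each $\G_L$ is closed, so $\LL$ is unbounded on
them. Thus, even in the plane and within the class covered by
Theorem~\ref{thm:neeman}, no function of the isoperimetric constant bounds the
best Lipschitz constant.

For $n\ge3$, the example of Theorem~\ref{thm:fixed} also passes Milman's
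spectral test~\cite{Milman}. Let $0=\lambda_0\le\lambda_1\le\cdots$ denote the
min--max values of the Dirichlet form on $C_c^\infty(\R^n)$. We claim that
\[
  \lambda_k(\mu)\ge(1-Ca)^2\lambda_k(\gamma_n)\qquad\text{for all } k,
\]
where $C$ depends only on $n$ and $a$ is small. Integrating by parts with the
vector fields $w_j/|w_j|^2$ and $x$ gives the Hardy inequality
$\|g/|w_j|\|_2\le C(\|g\|_2+\|\nabla g\|_2)$ in $L^2(\gamma_n)$. The map
$f\mapsto g=f\sqrt{h/\E h}$ is an isometry from $L^2(\mu)$ to $L^2(\gamma_n)$,
and by~\eqref{eq:gradh},
\[
  \|\nabla g\|_2\le\|\nabla f\|_{L^2(\mu)}+Ca(\|g\|_2+\|\nabla g\|_2).
\]
For $k\ge1$, every $(k+1)$-dimensional space of test functions contains an
$f\ne0$ with $\|\nabla g\|_2^2\ge\lambda_k(\gamma_n)\|g\|_2^2\ge\|g\|_2^2$, and
the claim follows.

Finally, there are three things that we do not prove. First, we do not determine
the best exponent in Theorem~\ref{thm:particles}. Second, that theorem concerns
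labelled particles, and says nothing about maps into the space of unordered
configurations. Third, we do not decide the question in~\cite{Neeman} of whether
a bound on $\|V\|_\infty$ alone controls the Lipschitz constant.
Theorem~\ref{thm:forms} cannot give a negative answer to it, because a bounded
change of density changes $\|\cdot\|_\mu$ only by a bounded factor.

\end{document}
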